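\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Succinct presentations of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20D06, 20F05; Secondary 11T30, 11G20}

\begin{abstract}
Every finite simple group of Lie type of rank $n$ over the field with $p^e$ elements, other than a Ree group $^2G_2$, has a presentation whose length is polynomial in $\log n+\log p+\log e$. The previous bound was $O(\log n+e\log p)$. In particular, $\PSL(2,2^e)$ has a presentation of length polynomial in the double logarithm of its order. For these groups this is best possible up to the degree of the polynomial, and it cannot be achieved with boundedly many generators.
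\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL1} proved that a finite simple group of rank $n$ over $\F_q$, not of type $^2G_2$, has a presentation of length $O(\log n+\log q)$. This greatly improved the bound $O(\log^2|G|)$ of \cite{BGKLP,HS}. In \cite{GKKL2} they obtained the same estimate for bit-length with very few relations, and Leedham-Green and O'Brien \cite{LO} gave explicit presentations for the classical groups.

For prime fields a counting argument leaves little room for improvement. For $q=p^e$ it leaves an exponential amount of room: the name of the group occupies about $\log n+\log p+\log e$ bits, whereas $\log q=e\log p$. The source of the difference is the field, which the known presentations describe by writing out an irreducible polynomial of degree $e$. The final remark of \cite{GKKL2} points to the lack of more economical descriptions of finite fields as an obstacle to further progress. We will show that, up to a polynomial, presenting a simple group costs no more than naming it.

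\begin{thmA}
There is a constant $C$ with the following property. Let $G$ be a finite simple group of Lie type of rank $n$ over $\F_{p^e}$, not of type $^2G_2$, and let $\hat G$ be the corresponding universal (simply connected) group. Then
\begin{itemize}
\item[\rm(i)] $\hat G$ has a presentation of length at most $C\log n+(\log 2pe)^C$;
\item[\rm(ii)] $G$ has a presentation of length at most $(\log 2npe)^C$.
\end{itemize}
\end{thmA}

Thus, in fixed rank and characteristic, the length drops from $O(\log|G|)$ to $(\log\log|G|)^{O(1)}$. Unlike those in \cite{GKKL1,GKKL2}, our presentations do not have a bounded number of generators. This is unavoidable, as is some power of $\log e$:

\begin{thmB}
Suppose that $\SL(2,p^e)$, $p^e>4$, has a presentation with $k$ generators and length $\ell$. Then $\ell\ge e^{1/(4k)}$ and $\ell\ge\frac17\log e$.
\end{thmB}

There are two main steps in the proof of Theorem A. In Section~\ref{fields} we present $\F_{p^e}$ as the coordinate ring of a single closed point on an abelian variety of dimension $O(\log e)$ over $\F_p$. Frobenius acts on this point as a translation of order $e$, so that all field automorphisms are cheap to compute. Constructing finite fields from fibres of isogenies of elliptic curves is an idea of Couveignes and Lercier \cite{CL}, who also use an auxiliary extension of logarithmic degree. They compute an irreducible polynomial; we keep the defining equations instead.

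These equations have an unbounded number of variables. In Section~\ref{root} we turn them into a presentation of a root group. The usual tool for proving that a root group is abelian is Baumslag's trick \cite{Ba,BS}, whose cost is exponential in the number of variables. We show that polynomially many relations force enough commutativity for a subring of $p$-power powers. This suffices because finite fields are perfect.

Sections~\ref{rankone} and \ref{higher} assemble the groups from their root groups, along the general lines of \cite{GKKL1,GKKL2}. In Section~\ref{centre} we factor out the centre. This requires a root of unity for which we know no short formula in the field; we obtain it by a parallel computation inside the group.

\section{Preliminaries}\label{prelim}

Logarithms have base 2, and $g^h=h^{-1}gh$. The \emph{length} of a presentation is the number of generators plus the sum of the lengths of the relators. To \emph{name} an element is to adjoin generators and relations, without changing the group, so that it becomes a generator. By repeated squaring, a power $g^k$ of a generator can be named at a cost $O(\log k)$ in length. So can the product $g\,g^c\cdots g^{c^{k-1}}=(gc^{-1})^kc^k$.

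\smallskip\noindent\textbf{Small quantities.}
A number, or the size of a set or presentation, is \emph{small} if it is at most $(\log 2pe)^{O(1)}$. When we construct small objects from small objects, the new exponent depends only on the old one, and we do this a bounded number of times. Finitely many groups can always be ignored. In particular, in bounded rank we may assume that $p^e$ exceeds any given small quantity, and that $\hat G$ is perfect with trivial Schur multiplier \cite[Section~6.1]{GLS}.

\smallskip\noindent\textbf{Subgroups.}
Each group $J$ that we define will map onto the intended finite group. If some elements of $J$ satisfy defining relations for the subgroup generated by their images, then they generate a copy of that subgroup. We identify the two without comment.

\smallskip\noindent\textbf{Known presentations.}
We use the following.
\begin{itemize}
\item A rank 1 group with Borel subgroup $B=UT$ and $N=\langle T,w\rangle$ is presented by $B$ and $N$, amalgamated along $T$, together with the relations expressing each $x^w$, $1\ne x\in U$, as an element of $BwB$ \cite[Section~4]{St}. We call these the \emph{Steinberg relations}.
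\item In rank at least 2, and with finitely many exceptions, $\hat G$ is presented by its root groups and the commutator relations between non-opposite root groups. See \cite{St,Gr}, \cite[Section~2.9]{GLS} and \cite[Sections 5.1, 5.2]{GKKL1}.
\item $A_N$ has a presentation of length $O(\log N)$ in which any even cycle $(i,i+1,\dots,j)$, and any element of bounded support, can be named at a cost $O(\log N)$ \cite[Theorem~C and Section~3.4]{GKKL2}.
\end{itemize}

\section{Finite fields}\label{fields}

\subsection{Short elements}
Let $K=\F_{p^e}$ and $X\subset K$. A \emph{program} over $X$ is a sequence in $K$ that begins with $1$, and in which every later term is
\begin{enumerate}
\item an $\F_p$-linear combination of two earlier terms, or
\item the product of an earlier term and an element of $X$, or
\item (only if $p>7$) the product of two earlier terms.
\end{enumerate}
It is \emph{skew} if (3) is not used. An element is \emph{short} (over $X$) if it is a quotient of two terms of a small program.

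A skew program can be restarted with any term in place of $1$. Hence the product of terms of programs of sizes $L$ and $L'$ is a term of a program of size $O(L+L')$, which is skew if the two given ones are.

\begin{lemma}\label{trans}
If $Y$ is a small set of elements that are short over $X$, then every element that is short over $Y$ is short over $X$.
\end{lemma}

\begin{proof}
Put $Y$ over a common denominator $D$. Given a skew program $c_1,\dots,c_L$ over $Y$, compute the elements $D^jc_i$, $i\le j\le L$, by a program over $X$. If $p>7$, simply keep track of numerators and denominators.
\end{proof}

In particular, sums and products of a small number of short elements are short, as are their quotients. Call a small set $X$ \emph{good} if
\begin{itemize}
\item[(G1)] the commutative $\F_p$-algebra $K$ is generated by $X$ and defined by relations of bounded degree in the elements of $X$;
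\item[(G2)] $x^\tau$ is short for all $x\in X$ and $\tau\in\mathrm{Aut}\,K$; and
\item[(G3)] the multiplicative group of each subfield of $K$ has a short generator.
\end{itemize}
By linear algebra, a small number of relations suffices in (G1). By (G2) and Lemma~\ref{trans}, automorphisms preserve shortness.

\subsection{Existence of good sets}

\begin{proposition}\label{good}
Every finite field has a good subset.
\end{proposition}

\begin{proof}
We may assume that $e>1$. Choose a prime $d\nmid e$ with $2\log e\le d=O(\log e)$. Let $k=\F_{p^d}$, so that $|k|\ge e^2$ and $K\otimes k$ is a field.

Every integer $M\not\equiv1\pmod p$ in the Hasse interval is the order of a \emph{cyclic} group $E(k)$ for some elliptic curve $E/k$ \cite{Ru}. The upper half of that interval contains two consecutive multiples of $e$, and they are not both $1$ modulo $p$. So we can choose $E$ such that $E(k)$ is cyclic and its order is a proper multiple of $e$. Let $Q\in E(k)$ have order $e$.

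Let $\mathbf A$ be the Weil restriction of $E$ to $\F_p$, so that $\mathbf A(R)=E(R\otimes k)$ for every commutative $\F_p$-algebra $R$. Let $F$ be its Frobenius endomorphism. The isogeny $F-1$ is \'etale and surjective, with kernel $E(k)$. Choose a geometric point $P$ with $F(P)=P+Q$. Then $P_0=eP$ lies in $E(k)$, and by adding an element of $E(k)$ to $P$ we may assume that $P_0\ne0$. The equations
\begin{equation}\label{fibre}
F(V)=V+Q,\qquad eV=P_0
\end{equation}
define an \'etale subscheme of $\mathbf A$. Two solutions differ by an element of $E(k)[e]=\langle Q\rangle$. So the solutions are the $e$ points $P+jQ$, which $F$ permutes transitively. Thus \emph{the subscheme \eqref{fibre} is isomorphic to $\mathrm{Spec}\,K$}, and $P\in E(K\otimes k)$.

Compute $P+Q$ by the chord formula. By doubling and adding $P$, compute $eP$, and also $(e/f)P$ for each prime power $f$ dividing $e$. This takes $O(\log^2e)$ steps. Since $iP\notin E(k)$ for $0<i<e$, and $eP\ne0$, the denominator in each chord or tangent formula is nonzero. Fix a basis of $k$ over $\F_p$, so that an element of $K\otimes k$ has $d$ \emph{components} in $K$. Let $X$ consist of the components of the affine coordinates of all these multiples of $P$, and of the inverses of all these denominators. If $p>7$, also include the intermediate values needed to raise the components of $P$ to the power $p$ by repeated squaring.

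(G1) Consider the equation of $E$, the definitions of the inverses and powers, the addition formulas and \eqref{fibre}. Written in components, these are relations of bounded degree. They define a nonempty open subscheme of $\mathrm{Spec}\,K$, and hence define $K$.

(G2) We have $F^j(iP)=iP+ijQ$. So $F^j$ maps each of our coordinates and inverses to a quotient $z_1/z_2$, where $z_1,z_2$ are polynomials over $k$ of bounded degree in the coordinates of boundedly many of the points $iP$. The components of $z_1$ and $z_2$ are short. Let $z$ be the product of the $d-1$ other conjugates of $z_2$ under $\mathrm{Gal}(k/\F_p)$. Multiplication by any one of them is given by a $d\times d$ matrix with short entries. Therefore the components of $z_1z$, and the element $z_2z\in K^*$, are computed by a small skew program over short elements. Now use Lemma~\ref{trans}. The conjugates of the additional powers are short because rule (3) is allowed for $p>7$.

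(G3) If $f$ is a prime power dividing $e$, the $F$-orbit of $(e/f)P$ has length $f$. So the components of this point generate $\F_{p^f}$. One of them does so on its own, since the subfields form a chain. The sum of elements of coprime degrees generates their compositum. Hence, for every $f\mid e$, there is a short $\theta$ with $\F_{p^f}=\F_p[\theta]$.

By a theorem of Shoup \cite[Theorem~1.1]{Sh}, some polynomial of degree $l$ in $\theta$ over $\F_p$ generates $\F_{p^f}^*$ as soon as $p^l>c\,s^4(\log s+1)^4f^2$. Here $c$ is an absolute constant and $s\le f\log p$ is the number of prime divisors of $p^f-1$. We can take $l=O(\log 2e)$, so this generator is short.
\end{proof}

Twisted groups involve two fields, so we need to compare their good sets.

\begin{lemma}\label{sub}
Let $X\subset K$ be good.
\begin{itemize}
\item[\rm(i)] Any small set of short elements lies in a good set $X'\supseteq X$ consisting of short elements.
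\item[\rm(ii)] If $[K:K_0]\le3$, then $K_0$ has a good subset $X_0$ such that an element of $K_0$ is short over $X_0$ if and only if it is short over $X$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Adjoin the terms of the relevant programs, the inverses of the denominators, and the quotients. Each is defined by a relation of degree at most 2.

(ii) Let $\zeta$ be a short generator of $K^*$, with minimal polynomial $\mu$ over $K_0$. Take coordinates with respect to the basis $1,\zeta,\dots$ of $K/K_0$. By (G2) and Cramer's rule, the coefficients of $\mu$ and the coordinates of short elements are short. Let $Y$ consist of the coefficients of $\mu$ and the coordinates of the elements of $X$. Then $K_0=\F_p[Y]$. Running programs in coordinates shows that elements of $K_0$ that are short over $X$ are short over $Y$.

Use (i) to find $X'\supseteq X\cup Y\cup\{\zeta\}$, and let $X_0\supseteq Y$ be the set of coordinates of its elements. Only (G1) remains to be checked. Let $R_0$ be the algebra on $X_0$ defined by all true relations up to a sufficiently large constant degree. By (G1) for $X'$, there is a homomorphism $K\to R_0[t]/(\mu(t))$ that sends each $x\in X'$ to the element with the same formal coordinates. It sends $\zeta$ to $t$, and $Y$ into $R_0$. So it maps $K_0$ into $R_0$, and comparing coordinates shows that it maps $K_0$ onto $R_0$. Hence $R_0\cong K_0$.
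\end{proof}

From now on the largest field involved in $\hat G$ has a fixed good subset, and $\F_q$ has the one given by Lemma~\ref{sub}(ii).

\section{Root groups}\label{root}

Let $a\in K^*$ act on the additive group $K$ as multiplication by $a^2$, as it does in $\SL(2,K)$. We write $u(c)$ and $h_a$ for the elements $c\in K$ and $a\in K^*$ of the semidirect product, and $u=u(1)$.

\begin{proposition}\label{module}
Let $S$ be a small set of nonzero short elements. There are a small set $A\supseteq S\cup\{1\}$ of nonzero short elements, a small list $\mathcal C$ of short elements beginning with $1$, and a small set $\cR$ of relations satisfied by the $h_a$ $(a\in A)$ and $u(c)$ $(c\in\mathcal C)$, such that the following hold.
\begin{itemize}
\item[\rm(a)] Each relator is a product of boundedly many factors $h_a^{\pm1}$ and $u(c)^k$, $|k|\le p$.
\item[\rm(b)] $\cR$ states that the $h_a$ commute, and expresses each $u(c)$ after the first in terms of earlier ones and the $h_a$.
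\item[\rm(c)] In any group in which $\cR$ holds, $c\mapsto u(c)$ extends to a homomorphism defined on the additive group $K$, and $u(c)^{h_a}=u(a^2c)$ for all $c\in K$, $a\in A$.
\item[\rm(d)] Each $a\in A$ is a quotient of two elements of $A\cap\mathcal C$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\zeta$ be a short generator of $K^*$. If $p>7$, enlarge $X$ so that it contains $S$ and $\zeta$, using Lemma~\ref{sub}(i). All programs below can then be taken to be skew. We build $A$, $\mathcal C$ and $\cR$ as we go, beginning with the relations $u^p=1$ and $[h_a,h_b]=1$.

\smallskip
1. \emph{A fixed metabelian group.} Put
\[
(\cO,r,m)=\begin{cases}(\Z[1/210],\,1,\,6)&\text{if }p>7,\\ (\F_p,\,p^3,\,p^3-1)&\text{if }p\le7,\end{cases}
\qquad m'=m+2r,\qquad k=m'+1 .
\]
In $\cO$, each multinomial coefficient of order $m$ or $m'$ is zero or a unit, and $\binom mj$ and $\binom{m'}j$ are units for $0\le j\le5$.

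Take indeterminates $\Theta,\xi_1,\dots,\xi_k$. Let $\mathcal L$ be the set of forms $\sum_i\Theta^{j_i}\xi_i$ with $0\le j_i\le m'$. Let $\cF_0$ consist of $\Theta$, all $\Theta^j-\Theta^i$ with $0\le i<j\le m'$, and also $2,3,5,7$ if $p>7$. Let
\[
\cF=\cF_0\cup\{\xi_i,\ \xi_i/\ell,\ \xi_i/\ell-1\mid 1\le i\le k,\ \ell\in\mathcal L\},\qquad \cF^+=\cF\cup(\cF+1),
\]
and let $R_0=\cO[f^{\pm1}\mid f\in\cF_0]$ and $R=\cO[f^{\pm1}\mid f\in\cF^+]$. Let $T_0$ be the free abelian group on symbols $h_f$, $f\in\cF^+$. Let $h_f$ act on $R$ as multiplication by $f^2$ if $p$ is odd, and by $f$ if $p=2$. Since $2f=(f+1)^2-f^2-1$, the $\Z T_0$-module $R$ is generated by $1$ in all cases.

We claim that $\Pi=R\rtimes T_0$ is finitely presented. By Bieri and Strebel \cite{BS}, it suffices to find, for each nonzero homomorphism $\chi\colon T_0\to\mathbb R$, an element of $\Z T_0$ annihilating $R$ whose support has a unique $\chi$-minimum or a unique $\chi$-maximum, with coefficient $\pm1$. Choose $f\in\cF$ such that $\chi$ does not vanish on both $s=h_f$ and $t=h_{f+1}$. The minimum or the maximum of $0,\chi(s),\chi(t)$ is attained only once. So we can use $1+s^2+t^2-2s-2t-2st$ if $p$ is odd, and $1+s+t$ if $p=2$.

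There are just five groups $\Pi$. Fix a finite presentation of each, on the generators $u=1\in R$ and $h_f$.

\smallskip
2. \emph{Copies of $\Pi$.} If $p$ is odd, let $A_0$ consist of the nonzero elements among $x$ and $x+1$, $x\in X$, and let $r'=r$. If $p=2$, let $A_0$ consist of the nonzero $\sqrt x$, $x\in X$, and let $r'=2r$. List $A_0$ as $a_1,\dots,a_s$, with repetitions if necessary to make $s\ge k$. Since $r'$ is a power of $p$, the elements $b_i=a_i^{1/r'}$ are short.

Let $\theta,y_0,\dots,y_s$ be powers of $\zeta$ with small exponents, and put $y_{s+i}=b_iy_i^2/y_0$ for $1\le i\le s$. By a \emph{tuple} we mean a sequence $I$ of $k$ distinct indices from $\{0,\dots,2s\}$. We choose the exponents so that $f(\theta,y_I)$ is defined and nonzero for all $f\in\cF^+$ and all tuples $I$. This is possible because the $y_j$ are nonzero multiples of distinct nonconstant monomials in $y_0,\dots,y_s$. Indeed, the product of all the numerators and denominators involved is then a nonzero Laurent polynomial of small degree in $\theta,y_0,\dots,y_s$.

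Put $S\cup\{1\}$, $A_0$ and all $f(\theta,y_I)$ into $A$. For each tuple $I$, impose the relations of $\Pi$ with $h_{f(\theta,y_I)}$ substituted for $h_f$. These hold in $K\rtimes K^*$: map $R$ to $K$ by evaluation, followed by squaring if $p=2$. Write $g_j=h_{y_j}$ if $p$ is odd and $g_j=h_{y_j}^2$ if $p=2$. Also impose
\begin{equation}\label{lattice}
h_{a_i}=(g_{s+i}\,g_0\,g_i^{-2})^r\qquad(1\le i\le s).
\end{equation}

\smallskip
3. \emph{Commutativity.} Consider any group satisfying the relations so far, and let $H=\langle h_a\mid a\in A\rangle$. Each tuple gives a homomorphism from $\Pi$ to this group. Rename the variables of a tuple $Y_j$, $j\in I$, and write $u(\phi)$ for the image of $\phi\in R$. Then $u(\phi)^{g_j}=u(Y_j^2\phi)$ for $j\in I$. If $\rho\in R_0$ and $\mu$ is a monomial in the $Y_j$, then $u(\rho\mu)$ does not depend on the choice of a tuple containing the variables of $\mu$. For it is given by a word that involves only $\Theta$ and those variables.

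Fix a tuple and an element $t\in H$, and consider the additive group
\[
\cK=\{\phi\in R\mid [u,u(\phi)^t]=1\}.
\]
Let $a=Y_i/\ell$ with $i\in I$ and $\ell\in\mathcal L$. We claim that
\begin{equation}\label{six}
\phi,\phi a,\dots,\phi a^5\in\cK\quad\Longrightarrow\quad \phi a^j\in\cK\ \text{ for all }j\in\Z .
\end{equation}
For $b\in\{1,a,a\pm1\}$ we have $\psi/b^2\in\cK$ if and only if $u(b^2)$ commutes with $u(\psi)^t$. Now use $(a+1)^2+(a-1)^2=2a^2+2$ and $u^p=1$ if $p$ is odd, and $(a+1)^2=a^2+1$ if $p=2$. It follows that, when both $\psi/(a\pm1)^2$ lie in $\cK$, we have $\psi\in\cK$ if and only if $\psi/a^2\in\cK$. Take $\psi=\phi a^2(a^2-1)^2$ and $\psi=\phi(a^2-1)^2$. We find that $\phi,\dots,\phi a^4\in\cK$ implies $\phi a^6,\phi a^{-2}\in\cK$, and \eqref{six} follows.

For $\nu\in\{m,m'\}$, let $P_\nu(t)$ be the statement that $u$ commutes with $u(\rho\mu)^t$ for all $\rho\in R_0$ and all monomials $\mu$ that have nonzero coefficient in $(Y_0+\dots+Y_{2s})^\nu\in\cO[Y_0,\dots,Y_{2s}]$. We claim that, if $\{\nu,\nu'\}=\{m,m'\}$, then for every $i$
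\begin{equation}\label{step}
P_\nu(t)\ \Longrightarrow\ P_{\nu'}\big(t\,g_i^{(\nu-\nu')/2}\big).
\end{equation}
Let $\mu$ be one of the monomials in $P_{\nu'}$. Choose a tuple containing $i$ and the variables of $\mu$. Let $\ell\in\mathcal L$ and $\rho\in R_0$. For $j\le5$, the polynomial $\ell^{\nu-j}Y_i^j$ is, up to a unit, the coefficient of $\lambda^j$ in $(\ell+\lambda Y_i)^\nu$. It is therefore an $R_0$-combination of the monomials in $P_\nu$. So \eqref{six} applies to $\phi=\rho\ell^\nu$, and gives $\rho\,\ell^{\nu'}Y_i^{\nu-\nu'}\in\cK$. By interpolation at the points $1,\Theta,\dots,\Theta^{m'}$, the monomial $\mu$ is an $R_0$-combination of the powers $\ell^{\nu'}$, $\ell\in\mathcal L$. Hence $R_0\,\mu Y_i^{\nu-\nu'}\subseteq\cK$, which proves \eqref{step}.

Since $m$ is even when $p$ is odd, some power $t_0$ of $h_{y_0}$ acts as multiplication by $Y_0^{-m}$. Then $P_m(t_0)$ holds, because $R$ is abelian. By \eqref{step}, $P_m(t_0t)$ holds for every $t$ in the group generated by the $(g_ig_j^{-1})^r$. Taking $\mu=Y_0^m$ gives $[u,u^t]=1$ for all such $t$. By \eqref{lattice}, this applies to all $t\in H_0=\langle h_a\mid a\in A_0\rangle$. Thus \emph{$U=\langle u^{H_0}\rangle$ is abelian}.

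\smallskip
4. \emph{The field.} Let $\mathcal E$ be the $\F_p$-algebra of endomorphisms of $U$ generated by the group $H_0$. It is commutative, and its elements are determined by their effect on $u$. For $x\in X$ define $\hat x\in\mathcal E$ by
\[
\hat x=\tfrac12(h_{x+1}-h_x-1)\quad(p\text{ odd}),\qquad \hat x=h_{\sqrt x}\quad(p=2),
\]
where $h_0$ means $0$. Any skew program can now be applied to $u$, with $\hat x$ in place of $x$. This uses one new generator $u(c)$ and one relation for each term $c$, as in (a) and (b).

In this way impose the relations (G1) on the $\hat x$. For odd $p$ also impose $h_x=\hat x^2$ in $\mathcal E$, which implies $h_{x+1}=(\hat x+1)^2$. Then $x\mapsto\hat x$ extends to a surjection $K\to\mathcal E$. This gives the homomorphism $K\to U$ in (c).

Finally, write each $a\in A$ as $c/c'$ for terms $c,c'$ of a small program. Add $c$ and $c'$ to $A$; they are written with denominator $1$. Let $\mathcal C$ include programs containing all of $c,c',c^2,c'^2$, and impose
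\[
u(c'^2)^{h_a}=u(c^2).
\]
Since $h_a$ commutes with $H_0$, and $u(c'^2)$ generates the $\mathcal E$-module $U$, it follows that $h_a$ acts on $U$ as $a^2$. This proves (c) and (d). The number of tuples is at most $(2s+1)^k$ with $k$ bounded, so all sets involved are small.
\end{proof}

\section{Rank 1 groups}\label{rankone}

An element of a group of bounded rank will be called \emph{short} if it is a product of boundedly many root elements and torus elements having short coordinates.

\begin{proposition}\label{one}
Let $L$ be $\SL(2,q)$, $\SU(3,q)$ or $\Sz(q)$. Any small set of short elements of $L$ can be included among the generators of a small presentation of $L$.
\end{proposition}

We cannot afford a relation stating the order of the torus. In each case the superfluous torus elements will be central in a perfect group, and hence trivial.

\subsection{$\SL(2,q)$}\label{sl2}
We use
\[
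u(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad h_a=\begin{pmatrix}a^{-1}&0\\0&a\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Apply Proposition~\ref{module}, with $S$ containing a short generator $\zeta$ of $\F_q^*$ and the nonzero coordinates of the elements to be named. Let $J$ have the following presentation.

\smallskip\noindent\textbf{Generators:} $u(c)$ $(c\in\mathcal C)$, $h_a$ $(a\in A)$, $w$.

\smallskip\noindent\textbf{Relations:}
\begin{enumerate}
\item $\cR$, and $h_1=1$.
\item $h_a^w=h_a^{-1}$ for $a\in A$, and $[w^2,u]=1$.
\item $wh_c=u(c)\,u(c)^{h_c^{-1}w}\,u(c)$ for $c\in A\cap\mathcal C$.
\item $h_a=h_ch_{c'}^{-1}$ for $a\in A$, where $a=c/c'$ is as in Proposition~\ref{module}(d).
\end{enumerate}

By (1), $J$ contains $U\cong\F_q$, and the abelian group $H=\langle h_a\rangle$ acts on it as the torus does. By (3) and (4), $J=\langle U,U^w\rangle$. So $J$ is perfect, since $U=[U,H]$. By (2), $w^2$ and $C_H(U)$ are central. Modulo them we have the subgroups $B$ and $N$ of $\PSL(2,q)$.

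If $q$ is odd, then $A\cap\mathcal C$ contains $1$ and a nonsquare, because $\zeta$ is a quotient of two of its elements. So for every $q$ the $H$-conjugates of (3) give all the Steinberg relations. Thus $J$ is a perfect central extension of $\PSL(2,q)$ that maps onto $\SL(2,q)$, and hence $J\cong\SL(2,q)$.

For $a=c/c'\in S$, the element $u(a)=u(cc')^{h_{c'}^{-1}}$ is named by running a program for $cc'$. This proves Proposition~\ref{one} in this case.

\smallskip
The other two cases use the following observation. Suppose that $V$ is a subgroup identified with the additive group of a field. Suppose that elements $s,t$ act on it as multiplication by $\lambda,\lambda'$, and that $u^t\in u\,u^sV$. If $v\in V$ commutes with two of $u,u^s,u^t$, then it commutes with the third. Taking $v=g\lambda'$, we see that
\begin{equation}\label{three}
\text{if two of $g,\ g\lambda',\ g\lambda'/\lambda$ lie in $C_V(u)$, then so does the third.}
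\end{equation}

\subsection{Unitary groups}
Write $U=\{(\alpha,\beta)\mid\beta+\bar\beta=-\alpha\bar\alpha\}$ and $Z=Z(U)$, and let $h(t)$, $t\in\F_{q^2}^*$, be the torus elements. The subgroup $L_0=\langle Z,w\rangle\cong\SL(2,q)$ contains $T_1=h(\F_q^*)$, and $(\alpha,\beta)^{h(t)}=(t\alpha,t^2\beta)$ for $t\in\F_q^*$. Let $\zeta$ be a short generator of $\F_{q^2}^*$. Put $a=\zeta\bar\zeta$ and $\gamma=\zeta-\bar\zeta$. Choose short $u_i=(\alpha_i,\beta_i)$ with $\alpha_1=1$, $\alpha_2=\zeta$.

Apply Proposition~\ref{module} to $\F_q$ with $a\in S$. Substitute $u_i(c)=(c\alpha_i,c^2\beta_i)$ for $u(c)$ and $h(b^2)$ for $h_b$. By part (a), every relator in $\cR$ evaluates to a short element of $Z$. Take a small presentation of $L_0$ in which all the short elements of $L_0$ used below are named, and let $J$ have the following presentation.

\smallskip\noindent\textbf{Generators:} those of $L_0$; $u_i(c)$ $(i=1,2,\ c\in\mathcal C)$; and $h$, standing for $h(\zeta)$.

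\smallskip\noindent\textbf{Relations:}
\begin{enumerate}
\item The relations of $L_0$.
\item For $i=1,2$, each relator in $\cR$ equals its value in $Z$.
\item $u_i^{h(a+1)}=u_i\,u_i^{h(a)}z_i$, with the appropriate $z_i\in Z$.
\item $u_i$ commutes with $(0,\gamma a^j)$ for $0\le j\le3$.
\item $[u_1,u_2]$ and $[u_1,u_2^{h(a)}]$ equal their values in $Z$.
\item $u_i^{h(a)}=u_i^{h(b^2)}\big(u_i^{h(b'^2)}\big)^{-1}z_i'$, where $z_i'\in Z$ and $a=b^2-b'^2$ with $b,b'\in\F_q^*$ short. We include $b,b'$ in $S$.
\item The action of $h$ on three short generators of $L_0$, and each $u_i^h$ written as a product of at most two $T_1$-conjugates of $u_1,u_2$ and an element of $Z$.
\item The Steinberg relations for the three elements $(\zeta^j,\beta)$, $j=0,1,2$, of $U$ with $\beta\in\zeta\gamma\F_q^*$.
\end{enumerate}
In (6) one can take $(a\pm1)/2$ if $q$ is odd, and $\sqrt a+1$ and $1$ if $q$ is even. In (8), elements of $U$ are written as in (7). The torus element that occurs is $h^{\pm1}$ times a short element of $T_1$.

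By (3), (4) and \eqref{three}, applied to $g$, $g(1+a)^2$ and $g(1+a^{-1})^2$, each $u_i$ centralizes $Z$. By (2), (6) and Proposition~\ref{module}, the $T_1$-conjugates of $u_i$ generate a copy of $\F_q$ modulo $Z$, with the correct action of $T_1$. These two copies commute modulo $Z$, by (5) and \eqref{three} applied to $g$, $g(1+a)$ and $g(1+a^{-1})$. So $J$ contains $U$.

By (7), $h$ acts correctly on $U$ and $L_0$. Hence $h^{q+1}h(a)^{-1}$ is central. By (8), $J$ is perfect. The quotient $\bar J$ by that central element contains $B$ and $N$, and it suffices to show that $\bar J\cong\SU(3,q)$. The fact that boundedly many Steinberg relations suffice is due to Hulpke and Seress \cite{HS}. We check it for our short ones.

The graph on the cosets of $B$ in $\bar J$, with edges given by $BwB$, covers the complete graph on the isotropic points. We must show that every triangle lifts to a closed path. Give a triangle $\langle v_1\rangle,\langle v_2\rangle,\langle v_3\rangle$ the invariant
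\[
\gamma\,(v_1,v_2)(v_2,v_3)(v_3,v_1)\in\F_{q^2}^*/\F_q^* .
\]
This is an alternating 2-cocycle. The triangle corresponding to the Steinberg relation for $(\alpha,\beta)$ has invariant $(\beta\gamma)^{\pm1}$. The triangles with a given invariant form one $\GU(3,q)$-orbit.

Let $\Sigma$ be the set of invariants all of whose triangles lift. Invariant $1$ means collinear, so $1\in\Sigma$ by (1). Any other invariant gives at most three $\SU(3,q)$-orbits, represented by $\alpha=1,\zeta,\zeta^2$. So $\zeta\in\Sigma$ by (8). Also $\Sigma=\Sigma^{-1}$.

Let $c,c'\in\Sigma\setminus\{1\}$ be distinct. They are represented by elements $(1,\beta)$ and $(1,\beta')$ of $U$. The two corresponding triangles are faces of a tetrahedron. Its third face is collinear, and so its fourth has invariant $(c/c')^{\pm1}$. Three faces lift, hence so does the fourth, and the same is true for every $\GU(3,q)$-image of this tetrahedron. Thus $\Sigma$ is a subgroup containing $\zeta$, and all triangles lift.

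Short elements of $U$ are named as in (7). A short torus element $h(t)$ with $t\notin\F_q$ is named by the Steinberg relation for $(1,\beta)$, $\beta\in t\gamma\F_q^*$.

\subsection{Suzuki groups}
Let $\sigma$ be the automorphism of $\F_q$ whose square is $x\mapsto x^2$. We use the formulas \cite{Su}
\[
(\alpha,\beta)(\alpha',\beta')=(\alpha+\alpha',\ \beta+\beta'+\alpha\alpha'^\sigma),\qquad
(\alpha,\beta)^{h(t)}=(t\alpha,\ t^{1+\sigma}\beta).
\]
Put $u=(1,0)$, $z=(0,1)$ and $Z=Z(U)$. The involution $w$ inverts the torus, and
\begin{equation}\label{suz}
z^w=w^\rho\qquad\text{for some }\rho\in\{u,u^{-1}\}.
\end{equation}
As Suzuki showed, this one Steinberg relation implies the others. Indeed, its conjugates give those for $z^{h(t)}$ and $(\rho^{\pm1})^{h(t)}$. Multiplying two of its conjugates gives those for $\rho^{h(t)}(\rho^{-1})^{h(t')}$, and these are the remaining nontrivial elements of $U$. We construct a presentation in three stages.

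\smallskip
1. \emph{The group $Z$.} Let $Y=X\cup X^\sigma$, let $\zeta$ be a short generator of $\F_q^*$, and put $a_1=\zeta$, $a_2=\zeta^{3+\sigma}$. Apply Proposition~\ref{module}, with $S$ containing the square roots of the $a_i$, the $a_i+1$ and the nonzero elements of $Y$. This gives $A$, $\mathcal C$ and $\cR$. When $(c,0)$ is substituted for $u(c)$ and $h(a^2)$ for $h_a$, each relator evaluates to a short element of $Z$.

The map $t\mapsto t^{1+\sigma}$ and its inverse $t\mapsto t^{\sigma-1}$ preserve shortness. So a second application of Proposition~\ref{module} presents $Z$ together with the action of a small set of commuting \emph{torus generators}. We choose these to include all $h(a^2)$, $a\in A$, and elements that act on $Z$ as the nonzero members of $Y$. We also include enough of them to name, as conjugates of $z$, all nontrivial elements of $Z$ used in the next stage.

\smallskip
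2. \emph{The group $U$.} Adjoin the generators $(c,0)$, $c\in\mathcal C$. Set each relator in $\cR$ equal to its value in $Z$, and do the same for $\big(u\,u^{h(a_i)}\big)^{-1}u^{h(a_i+1)}$. Require $u$ to commute with $(0,\zeta^{i+j\sigma})$ for all $(i,j)\in\Z^2$ in a sufficiently large disc of constant radius.

For $a\in\{a_1,a_2\}$, apply \eqref{three} to $g$, $g(1+a)(1+a^\sigma)$ and $g(1+a^{-1})(1+a^{-\sigma})$. We find that if $C_Z(u)$ contains $g$ and five of the six elements $ga^{\pm1},ga^{\pm\sigma},ga^{\pm(1+\sigma)}$, then it contains the sixth.

In the exponent lattice $\Z^2$ these six elements are the vertices of a hexagon with centre $g$. Its edges have directions $(1,0),(0,1),(1,1)$ for $a_1$, and $(3,1),(2,3),(5,4)$ for $a_2$. So every nonzero linear functional has a unique maximum on one of the two hexagons. By compactness, every sufficiently distant lattice point is a vertex of a translate of one of them whose centre and other vertices are closer to the origin. By induction on the distance, $u$ centralizes $Z$.

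Proposition~\ref{module}, applied modulo $Z$, now shows that our group contains $U$. The group $H_1=\langle h(a^2)\mid a\in A\rangle$ acts correctly on it, and $U=\langle u^{H_1}\rangle$.

If $\alpha,\beta$ are terms of small programs over $Y$, we can name $(\alpha,\beta)$. Run the program for $\alpha$ in $U$, obtaining some $(\alpha,\beta')$. Each element of $Y^\sigma$ is in $Y$ or is the square of an element of $Y$. So the displayed formulas show that $\beta'$ is a term of a small program over $Y$. Now run a program for $\beta+\beta'$ in $Z$.

\smallskip
3. \emph{The torus.} Adjoin $w$, with $w^2=1$ and \eqref{suz}. Each torus generator stands for some $h(c^2/c'^2)$, where $c,c'$ are terms of a small program. For each such $c$, and likewise for $c'$, adjoin a generator $k_c$ standing for $h(c^2)$, with the relations
\[
u^{k_c}=(c^2,0),\qquad (0,c^{1+\sigma})^{wk_c}=(wk_c)^{(c,0)^{\pm1}} .
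\]
The second is the conjugate of \eqref{suz} by $h(c)$. Set the torus generator in question equal to $k_ck_{c'}^{-1}$. Require the $k_c$ to commute and to be inverted by $w$.

Now $H=\langle k_c\rangle$ is abelian and contains $H_1$, so it acts correctly on $U$. The subgroup $C_H(U)$ centralizes $U$ and $U^w$, hence also $w$ by \eqref{suz}, and so is central. The quotient by it is $\Sz(q)$. In the abelianization, $U=[U,H_1]$ is trivial, hence so is $w$, and hence so is every $k_c$. Our group is therefore a perfect central extension of $\Sz(q)$, and so is $\Sz(q)$.

Any short torus elements can be included in the first stage, and they name the short elements of $U$. This completes the proof of Proposition~\ref{one}.

\section{Higher rank}\label{higher}

\subsection{Bounded rank}

\begin{proposition}\label{bounded}
Proposition~{\rm\ref{one}} holds for all groups $\hat G$ of bounded rank other than $^2G_2(q)$.
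\end{proposition}

\begin{proof}
We may assume that the twisted rank is at least 2. For each root group $U_\alpha$, the group $L_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$ is covered by Proposition~\ref{one}. The torus $T$ is generated by short elements $h_i$ of the fundamental subgroups $L_{\alpha_i}$.

Let $\beta\ne\pm\alpha$. The Frattini quotient of $U_\alpha$ is a vector space of dimension at most 3 over $\F_q$. Some subgroup of $C_T(U_\beta)$ induces on it a group of scalars of bounded index in $\F_q^*$. To see this, use a split one-parameter subgroup orthogonal to $\beta$. (For $^2F_4(q)$ the scalars are $t^{i+j\sigma}$ with $(i,j)\ne(0,0)$ bounded, and the index divides $i^2-2j^2$.) For large $q$ these scalars span $\F_q$ additively. So there is a bounded set $S_\alpha\subset U_\alpha$ of short elements whose $C_T(U_\beta)$-conjugates generate $U_\alpha$.

\smallskip\noindent\textbf{Generators:} those of small presentations of all the $L_\alpha$, naming the elements used below.

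\smallskip\noindent\textbf{Relations:}
\begin{enumerate}
\item The relations of the $L_\alpha$.
\item The action of each $h_i$ on a bounded set of short generators of each $L_\alpha$.
\item The commutator relations for $[x,y]$, where $x\in S_\alpha$, $y\in S_\beta$ and $\beta\ne\pm\alpha$.
\end{enumerate}

The coordinates on the right-hand sides of (2) and (3) are fixed rational expressions in short elements and their images under field automorphisms. They are therefore short.

By (2), $\langle h_i\rangle$ acts on each $L_\alpha$ as $T$ does. We verify all commutator relations by induction on the angle between $\alpha$ and $\beta$. Let $V$ be generated by the root groups strictly between them. By induction, $V$ maps injectively to $\hat G$ and is normalized by $U_\alpha$ and $U_\beta$. By (3), $S_\alpha$ and $S_\beta$ commute modulo $V$. Conjugating by $C_T(U_\beta)$ and then by $C_T(U_\alpha)$ shows that $U_\alpha$ and $U_\beta$ do so as well. Hence the commutator relations hold, and the group is $\hat G$.
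\end{proof}

\subsection{Classical groups}\label{classical}
Let $\hat G$ be classical of large rank. Write its root system in the usual way in $\mathbb R^N$. Then $\hat G$ contains $\SL(N,K)$, where $K=\F_{q^2}$ for unitary groups and $K=\F_q$ otherwise. In particular it contains the group $A_N$ of even permutation matrices. Let $G_j$ be generated by the root groups whose roots are supported on $\{1,\dots,j\}$. The group $G_8$ is universal of bounded rank. Let $J$ have the following presentation.

\smallskip\noindent\textbf{Generators:} those of a small presentation of $G_8$ and those of $A_N$.

\smallskip\noindent\textbf{Relations:}
\begin{enumerate}
\item The relations of $G_8$ and of $A_N$.
\item Two generators of $A_8$ in $A_N$ equal the corresponding elements of $G_8$.
\item A bounded set of short generators of $G_4$ commutes with two generators of $\Alt\{5,\dots,N\}$.
\end{enumerate}

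Each $A_N$-orbit of roots contains a root $\alpha$ supported on $\{1,2\}$. The stabilizer of $\alpha$ is generated by $\Alt\{5,\dots,N\}$ and elements of $A_8$. So it acts on $U_\alpha$ in $J$ as it does in $\hat G$. Conjugation by $A_N$ therefore gives well-defined copies of all the root groups. Any two of them lie in a common conjugate of $G_8$, and so satisfy the commutator relations.

Thus the root groups generate a normal subgroup of $J$ isomorphic to $\hat G$. It contains $G_8\ge A_8$, and hence also $A_N$. So $J\cong\hat G$. Together with Proposition~\ref{bounded}, this proves Theorem~A(i).

\section{The centre}\label{centre}

To prove Theorem A(ii) we must name generators of $Z(\hat G)$, of which at most two are needed. A root of unity of bounded order lies in a subfield of bounded degree over $\F_p$. It is therefore short, by (G3) and, for $p>7$, repeated squaring. In bounded rank this shows that central elements are short, and Proposition~\ref{bounded} applies.

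Now let $\hat G$ be as in Section~\ref{classical}. Let $d_j(t)\in\SL(N,K)$ be the diagonal matrix with $t^{-1}$ in position $1$, $t$ in position $j$, and $1$ elsewhere. A central element of order $m$ has the form
\begin{equation}\label{central}
z_0\prod_{j>8}d_j(\omega),\qquad z_0\in T\cap G_8,\quad \omega^m=1,\quad z_0^m=1 .
\end{equation}
The product can be named from $d_2(\omega)$ at a cost $O(\log N)$. This finishes the proof when $m$ is bounded. There remain the linear and unitary groups, for which $m\le2N+1$ and $m$ divides $|K^*|$.

\begin{lemma}\label{omega}
For some $\omega\in K^*$ of order $m$, the element $d_2(\omega)$ can be named at a cost polynomial in $\log 2Npe$.
\end{lemma}

\begin{proof}
Here ``polynomial'' means polynomial in $\log2Npe$. Let $f\le m$ be the order of $p$ modulo $m$, and let $\xi$ be a short generator of $\F_{p^f}^*\le K^*$. We take
\[
\omega=\xi^{(p^f-1)/m}=\prod_{0\le j<f}\big(\xi^{p^j}\big)^{a_j},\qquad
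a_j=\Big\lfloor\frac{p\,(p^{f-1-j}\bmod m)}m\Big\rfloor .
\]

\smallskip
1. \emph{One factor.} The binary digits of $a_j$ are computed from those of $j$ by a Boolean circuit of polynomial size. Such a circuit can be simulated by ring operations on $0,1\in K$.

For each $i$, (G2) provides small programs that apply the automorphism $x\mapsto x^{p^{2^i}}$ to $X$. The same programs work for every Galois conjugate of $X$. Apply them successively, using the digits of $j$ to select which results to keep. This yields the conjugate $X^{p^j}$, and then $\xi^{p^j}$ and its $a_j$th power.

Keep numerators and denominators separate throughout. We obtain a single circuit of polynomial size, using only addition, subtraction and multiplication, whose inputs are $1$, $X$ and the digits of $j$. Its outputs $\nu_j,\delta_j\in K^*$ satisfy $\nu_j/\delta_j=(\xi^{p^j})^{a_j}$. We arrange that $\nu_j=\delta_j=1$ for $j\ge f$.

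\smallskip
2. \emph{All factors at once.} Let $k$ be a power of $2$ with $N/8<k\le N/4$. Divide the first $3k$ coordinates into three blocks. For a diagonal $k\times k$ matrix $D$, let $E(D)$ be the elementary block matrix with $D$ in position $(1,2)$.

From $E(D)$ and $E(D')$ we obtain $E(D\pm D')$ by multiplication. We obtain $E(DD')$ by commutators and conjugation with block permutations. We can also shift the entries of $D$ cyclically by any amount, by conjugating with a power of the product of the $k$-cycles on the first two blocks. These permutations are even, and each can be named at a cost $O(\log N)$.

The elements $E(\diag(x,0,\dots,0))$, $x\in X\cup\{1\}$, are named by Proposition~\ref{bounded} and conjugation. By $O(\log k)$ shifts and additions we obtain each $E(xI)$. In the same way we obtain each $E(D_i)$, where the $j$th entry of $D_i$ is the $i$th binary digit of $j$.

We can now run the circuit on diagonal matrices, thereby treating $k$ consecutive values of $j$ at once. Boundedly many runs cover all $j<f$. Multiplying a diagonal matrix successively by its shifts through $1,2,4,\dots,k/2$ produces a scalar matrix whose entry is the product of the original entries. So we can name $E(\nu I)$ and $E(\delta I)$, where $\nu=\prod\nu_j$ and $\delta=\prod\delta_j$. Multiply by $\diag(1,0,\dots,0)$ and conjugate. This names $u(c)$ and $u(c^2)$, for $c\in\{\nu,\delta\}$, in the group $\SL(2,K)$ on the first two coordinates.

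\smallskip
3. \emph{Division.} Let $\zeta$ be a short generator of $K^*$. For each of these two values $c$, adjoin a generator $h$ with the relations
\[
[h,h_\zeta]=1,\qquad u(1)^h=u(c^2),\qquad wh=u(c)\,u(c)^{h^{-1}w}\,u(c).
\]
Since $K=\F_p[\zeta^2]$, the first two force $h$ to act on the root group as $c^2$. The third then says that $h=h_c$. Finally, $d_2(\omega)=h_\nu h_\delta^{-1}$.
\end{proof}

\noindent\textbf{Proof of Theorem A(ii).}
By taking powers in Lemma~\ref{omega}, we can name $d_2(t)$ for any $t$ with $t^m=1$. It remains to name $z_0$ in \eqref{central}. It is a product of torus elements of the fundamental rank 1 subgroups of $G_8$, each of order dividing $m$. Those in $\SL(N,K)$ are conjugate under $A_N$ to elements $d_2(t)$.

For a unitary group there is one more factor. In even dimension its parameter lies in $\F_q$ and has order dividing $q+1$, so it is $\pm1$.

In odd dimension it is $\diag(t,t,t^{-2})$ on three vectors of an orthonormal basis, where $t^m=1$. In such a basis $d_2(t)$ is $\diag(t^{-1},t^{-1},t,t)$ on four vectors, and
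\[
\diag(t,t,t^{-2},1,1)=\diag(t,1,t^{-1},t,t^{-1})\,\diag(1,t,t^{-1},t^{-1},t).
\]
An orthonormal basis of a hyperbolic plane can be written using the element $\zeta/(\zeta+\bar\zeta)$ of trace $1$ and an element $\lambda\in\F_{p^2}$ with $\lambda^{q+1}=-1$. Both are short. So, by the Bruhat decomposition, the elements of $G_8$ that conjugate $d_2(t)$ to the two displayed factors can be taken to be short. This names $z_0$. \qed

\section{Lower bounds}

\noindent\textbf{Proof of Theorem B.}
The homomorphisms $\SL(2,p^e)\to\SL(2,\overline{\F}_p)$ form a closed subset of affine space of dimension $4k$. Inversion in $\SL_2$ is linear in the entries, so this subset is defined by equations of degree at most $\ell$. By B\'ezout's inequality \cite{He}, it has at most $\ell^{4k}$ irreducible components.

Let $\zeta$ generate $\F_{p^e}^*$. The trace of the image of $\diag(\zeta,\zeta^{-1})$ takes only finitely many values, so it is constant on each component. On the Frobenius twists of the natural representation it takes the $e$ distinct values $\zeta^{p^i}+\zeta^{-p^i}$. Thus $e\le\ell^{4k}$.

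By introducing new generators we can also convert the presentation into one with at most $\ell$ generators, all of whose relators have length at most 3. The same argument then gives $e\le3^{4\ell}<2^{7\ell}$. \qed

\section{Concluding remarks}

\noindent\textbf{1.} Our exponent $C$ is large, mainly because of the tuples in Proposition~\ref{module}. For fields of small degree the bound in \cite{GKKL1} is better. We do not know whether length $O(\log n+\log p+\log e)$ is always possible.

\smallskip\noindent\textbf{2.} We have not treated the Ree groups $^2G_2(q)$. Presentations of these groups of length polynomial in $\log q$ have been announced by Hulpke, Kassabov, Seress and Wilson; see \cite{GKL}. Proposition~\ref{good} makes their twisting automorphism available, but one would also need a small sufficient set of Steinberg relations with short coordinates.

\smallskip\noindent\textbf{3.} Theorem A asserts only the existence of the presentations. Writing one down involves finding a generator of $\F_q^*$ among the short elements supplied by \cite{Sh}.

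\end{document}
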